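\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\title{A Clifford theorem for orbit closures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Lyapunov exponents tangent to a $\GL_2^+(\R)$-orbit closure of rank $r$ sum to at most $(r+1)/2$, in every genus. For $r\ge2$ we classify the case of equality: it occurs only for covers of certain hyperelliptic loci. We do so by showing that the leading terms of the one-forms tangent to an orbit closure can be multiplied. We also prove that, in each genus, all but finitely many non-arithmetic Teichm\"uller curves have Galois conjugate exponent at most $1/3$.
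\end{abstract}

\maketitle

\section{Introduction}

The closures of $\GL_2^+(\R)$-orbits of holomorphic one-forms $(X,\omega)$ govern the dynamics of rational billiards and of geodesics in moduli space. By work of Filip \cite{F1,F2}, they are algebraic varieties, cut out by real multiplication on a factor of the Jacobian and by linear relations among the zeros of $\omega$ in that factor. Kumar and Mukamel \cite{KM} found the first such relation with irrational coefficients. Deciding which factors and relations can occur is a central problem in the subject.

Let $\M$ be an orbit closure, and let $V\subset H^1(X,\C)$ be the image of its tangent space in absolute cohomology. The \emph{rank} of $\M$ is $r=\frac12\dim V$. The current form of a conjecture of Mirzakhani asserts that every orbit closure with $r\ge3$ is a locus of covers of a stratum of abelian or quadratic differentials. This is known when $r\ge g/2+1$, where $g$ is the genus \cite{AW2}. When $g$ is large compared with $r$, the space $V$ is a small part of the cohomology, and the classical theory of curves says little about it.

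In this paper we show that the holomorphic forms in $V$ nevertheless satisfy a Clifford inequality, as though they were all the forms on a curve of genus $r$. We do not prove Mirzakhani's conjecture. We obtain sharp bounds valid in every genus, and we prove the conjecture for the orbit closures attaining them.

\paragraph{The sum of the exponents.}
Let $1=\lambda_1\ge\dots\ge\lambda_r\ge0$ be the top $r$ Lyapunov exponents of the Kontsevich--Zorich cocycle on $V$, and set $\Lambda(\M)=\lambda_1+\dots+\lambda_r$. A \emph{hyperelliptic locus} is the set of orientation double covers of a stratum of quadratic differentials on the sphere.

\begin{theorem}\label{thm:main}
Every orbit closure $\M$ of rank $r$ satisfies
\[ \Lambda(\M)\le \frac{r+1}{2}. \]
For $r\ge2$, equality holds if and only if $\M$ is a locus of covers of the hyperelliptic locus of a stratum $\mathcal Q(2k_1,\dots,2k_m,-1^{2r+2})$.
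\end{theorem}

\noindent There is no hypothesis on the genus, the zeros, the relative periods or the field of definition. In rank two, where Mirzakhani's original conjecture fails \cite{MMW,EMMW}, the theorem says that $\lambda_2\le1/2$, with equality only for covers of the principal stratum in genus two.

\paragraph{Forms vanishing to high order.}
Let $E=V\cap\Omega(X)$ be the $r$-dimensional space of holomorphic forms in $V$. The \emph{weight} of a nonzero form $\alpha\in E$ is
\[ \theta(\alpha)=\min_P\frac{\ord_P\alpha+1}{\ord_P\omega+1}, \]
where $P$ ranges over the zeros of $\omega$. It is at most $1$, with equality only for multiples of $\omega$.

\begin{theorem}\label{thm:weight}
Let $\M$ have rank $r\ge2$, and let $\theta$ be the largest weight of a form in $E\setminus\C\omega$ on a generic surface of $\M$. Then $\theta\le1-1/r$. If $r\ge7$ and $\theta>1-1/(r-1)$, then $\M$ is a locus of covers of a hyperelliptic locus.
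\end{theorem}

\noindent Both hyperelliptic components of strata in genus $r$ satisfy the last inequality. They have $\theta=1-1/r$ and $\theta=1-2/(2r-1)$.

\paragraph{Real multiplication and Teichm\"uller curves.}
A closed orbit with real quadratic trace field determines a curve on a Hilbert modular surface. The Galois conjugate of its tangent plane has one non-negative exponent, which we call the \emph{conjugate exponent}. It is the ratio of the degrees of the two eigenform bundles, and is a basic invariant of the modular embedding \cite{MZ}.

\begin{theorem}\label{thm:third}
Every four-dimensional orbit closure of rank two defined over $\Q$ has $\lambda_2\le1/3$. In each genus, all but finitely many non-arithmetic closed orbits have quadratic trace field and conjugate exponent at most $1/3$.
\end{theorem}

\noindent The assertion about the trace field is due to Eskin, Filip and Wright \cite{EFW}. The bound is attained by the infinitely many Weierstrass curves in genus two. Exceptions do occur, since the regular decagon has exponent $1/2$ \cite{Ba}.

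\paragraph{Prior work.}
The filtration of the Hodge bundle by order of vanishing at the zeros of $\omega$ is due to Yu and Zuo \cite{YZ}. They combined it with Clifford's theorem to bound the sum of all $g$ exponents of a Teichm\"uller curve by $(g+1)/2$, and they studied the case of equality. Our passage from weights to exponents follows their idea. Clifford's theorem does not apply to the incomplete linear system $E$, and our main contribution is a substitute for it (Propositions \ref{prop:mult} and \ref{prop:clifford}). The variational formula we use is a form of the classical ones of Schiffer and Rauch.

The sums for hyperelliptic loci were computed in \cite{EKZ}. Earlier classification theorems treat full rank \cite{MW}, high rank \cite{AW2} and hyperelliptic components \cite{Ap}. For recent work on principal strata and on new examples, see \cite{Y,P1,P2}.

\paragraph{Outline.}
Section \ref{sec:back} collects the results we quote. In Section \ref{sec:mult} we multiply leading terms and bound the sum of the weights. In Section \ref{sec:exp} we compare weights with exponents. Section \ref{sec:eq} completes the proof of Theorem \ref{thm:main}. Theorems \ref{thm:weight} and \ref{thm:third} are proved in Sections \ref{sec:weight} and \ref{sec:third}.

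\section{Background}\label{sec:back}

\paragraph{Orbit closures.}
Let $\Sigma$ be the set of zeros of $\omega$. In period coordinates, an orbit closure $\M$ is locally a subspace $T\M\subset H^1(X,\Sigma;\C)$ defined over $\R$. Its unit area locus carries an ergodic $\SL_2(\R)$-invariant probability measure of Lebesgue class. Every closed invariant subset of a stratum is a finite union of orbit closures \cite{EM,EMM}. Moreover, $\M$ is algebraic \cite{F2} and $V$ is symplectic \cite{AEM}. We work on a finite manifold cover of the normalization of $\M$, and mark surfaces in local arguments.

A vector $c\in\C^\Sigma$ defines the relative class taking the value $c_Q-c_P$ on any path from $P$ to $Q$. A holomorphic form $\alpha$ defines a relative class $[\alpha]$ by integration.

\paragraph{Twisted torsion.}
The space $V$ and its symplectic complement $V^\perp$ are Hodge substructures of $H^1(X)$ \cite{F1}. By Filip's twisted torsion theorem \cite{F2}, the linear equations which define $\M$ are satisfied by the periods of every form in $E$. In other words,
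\begin{equation}\label{eq:filip}
[\alpha]\in T\M\quad\text{for all }\alpha\in E.
\end{equation}

\paragraph{Covers.}
We say that $\M$ is a \emph{locus of covers} of $\M_0$ if its surfaces are translation covers of surfaces in $\M_0$ and $V$ is pulled back from $\M_0$. The two orbit closures then have the same rank, exponents on $V$ and generic weights.

Call a surface \emph{minimal} if it does not properly cover a translation surface of genus at least two. Every $\M$ of rank at least two is a locus of covers of an orbit closure whose generic surface is minimal. To find it, take a surface with dense orbit and pass to its quotient of least genus; see \cite[\S3]{AW1}.

We will use the theorem of Mirzakhani and Wright \cite{MW} that an orbit closure with $V=H^1(X)$ is a component of a stratum or a hyperelliptic locus.

\paragraph{Lyapunov exponents.}
Give the Teichm\"uller disc $\tau\mapsto\operatorname{Re}\omega+\tau\operatorname{Im}\omega$ its metric of curvature $-4$. Let $\beta_1,\dots,\beta_r$ be a holomorphic frame of $E$ over it, and let $\|\cdot\|$ denote the Hodge norm. The Kontsevich--Forni formula \cite{FMZ,EKZ} states that
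\begin{equation}\label{eq:KF}
\Delta\log\|\omega\|=-2,\qquad \Delta\log\|\beta_1\wedge\dots\wedge\beta_r\|=-2\Phi,
\end{equation}
where $\Phi$ is a bounded function on $\M$. The integral of $\Phi$ over any orbit closure $\N\subset\M$ is the sum $\Lambda_\N(V)$ of the top $r$ exponents of $V$ over $\N$.

Let $\ell$ be the length of the shortest saddle connection. By the Siegel--Veech formula, $|\log\ell|$ is integrable over the unit area locus of $\N$.

\section{Multiplying leading terms}\label{sec:mult}

For $P\in\Sigma$ put $n_P=\ord_P\omega+1$. Near $P$, let $z=\int_P\omega$ and choose a coordinate $t_P$ with $t_P^{n_P}=z$. For a holomorphic form $\alpha$, let $y_\alpha$ be the collection of local primitives $\int_P\alpha$. It is an element of the ring $\mathcal O=\prod_P\C[[t_P]]$.

\paragraph{The variational formula.}
We write $L_D$ for the Lie derivative of a family of one-forms along a lift $D$ of a tangent vector to the universal curve.

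\begin{lemma}\label{lem:var}
Let $\xi=[\alpha]+c$ be a tangent vector to $\M$. It has a lift $D$, holomorphic along $X\setminus\Sigma$, such that $L_D\omega=\alpha$ and, near $P$,
\[ D=\partial+(y_\alpha-c_P)\frac{\partial}{\partial z}, \]
where $\partial$ is the lift keeping $t_P$ constant. If $\beta$ is a holomorphic section of $E$, then $\eta=L_D\beta$ is a meromorphic form without residues which represents the Gauss--Manin derivative $\nabla_\xi\beta\in V$. Near $P$,
\begin{equation}\label{eq:var}
\eta=d\big(\partial y_\beta+(y_\alpha-c_P)\,\beta/\omega\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $P_0\in\Sigma$ and let $Z=\int_{P_0}\omega$, a multivalued function on the universal curve. Define the lift by
\[ DZ=\int_{P_0}\alpha-c_{P_0}. \]
It is single-valued because the derivatives of the periods of $\omega$ are the periods of $\alpha$. Near $P$ we have $Z=Z(P)+z$, and the derivative of $Z(P)$ is $\int_{P_0}^P\alpha+c_P-c_{P_0}$. Hence $Dz=y_\alpha-c_P$. The remaining assertions follow by applying $D$ to a primitive of $\beta$.
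\end{proof}

By the bilinear relations, we can normalize the symplectic pairing so that, for every holomorphic form $\gamma$,
\begin{equation}\label{eq:res}
\langle\nabla_\xi\beta,\gamma\rangle=\sum_P\Res_P\,(y_\alpha-c_P)\frac{\beta\gamma}{\omega}.
\end{equation}

\paragraph{Leading terms.}
Grade the ring $\prod_P\C[t_P^{-1}]$ by giving $t_P^{-1}$ degree $1/n_P$. Define the \emph{degree} of $\alpha\in E$ to be $1-\theta(\alpha)$, and its \emph{leading term} to be the homogeneous part of $\alpha/\omega$ of that degree. Let $F_d\subset E$ consist of the forms of degree at most $d$. The leading terms of degree $d$, together with $0$, form a space $A_d\cong F_d/F_{<d}$. Thus
\[ A=\bigoplus_{0<d<1}A_d \]
has dimension $r-1$. The \emph{support} of a homogeneous element is the set of $P$ at which its component is nonzero.

Off a proper analytic subset of $\M$, the spaces $F_d$ form holomorphic subbundles of $E$, and the least order of vanishing of each $F_d$ at each $P$ is constant. We call this open set $\M^\circ$.

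\begin{proposition}\label{prop:mult}
On $\M^\circ$ we have $A_dA_e\subset A_{d+e}$ whenever $d,e>0$ and $d+e<1$.
\end{proposition}

\begin{proof}
Let $\alpha$ and $\beta$ have leading terms $a\in A_d$ and $b\in A_e$, and extend $\beta$ to a section of $F_e$. By (\ref{eq:filip}) we may apply Lemma \ref{lem:var} with $\xi=[\alpha]$.

The term $\partial y_\beta$ in (\ref{eq:var}) is $O(|z|^{1-e})$. The other term is $zab/(1-d)+o(|z|^{1-d-e})$. Therefore $\eta$ is holomorphic. Its class lies in $V$, so $\eta\in F_{d+e}$. The part of $\eta/\omega$ of degree $d+e$ is
\begin{equation}\label{eq:lead}
\frac{1-d-e}{1-d}\,ab,
\end{equation}
and so $ab\in A_{d+e}$.
\end{proof}

\paragraph{The Clifford inequality.}
Let $\Theta=1+\sum_d(1-d)\dim A_d$ be the sum of the $r$ weights of $E$ on $\M^\circ$. For $r\ge2$, let $\delta$ be the least degree occurring in $A$.

\begin{proposition}\label{prop:clifford}
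We have $\Theta\le(r+1)/2$. Suppose that $r\ge2$ and equality holds. Then:
\begin{enumerate}
\item $\delta=1/k$ for an integer $k\ge2$, and every degree in $A$ is at most $1-\delta$;
\item if $a\in A_\delta$ has maximal support $S'$, then $A_{j\delta}|_{S'}=a^{j-1}A_\delta$ for $1\le j<k$.
\end{enumerate}
\end{proposition}

\begin{proof}
We show by induction on dimension that any nonzero graded subspace with degrees in $(0,1)$, closed under products of degree less than $1$, has average degree at least $1/2$. We keep the notation $A$, $\delta$ for such a space.

Choose $a\in A_\delta$ with maximal support $S'$. The elements vanishing on $S'$ form a smaller space of the same kind, to which induction applies. On the quotient $A|_{S'}$, multiplication by $a$ is injective from degree $d$ to degree $d+\delta$ as long as $d+\delta<1$. So $A|_{S'}$ has a homogeneous basis made up of strings
\[ b,\ ab,\ \dots,\ a^jb\qquad\text{with}\quad \deg b\ge\delta,\quad \deg a^jb\ge1-\delta. \]
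Each string has average degree at least $1/2$. This proves the claim, and gives $\Theta\le1+(r-1)/2$.

If equality holds, every string has degrees $\delta,2\delta,\dots,1-\delta$. This gives $\delta=1/k$ and (2). The kernel of restriction, if nonzero, also has average degree $1/2$. Its least degree is some $\delta'\ge\delta$, so by induction its degrees are at most $1-\delta'\le1-\delta$.
\end{proof}

\section{From weights to exponents}\label{sec:exp}

Consider a holomorphic vector-valued function $W$ of a surface $(X,\omega)\in\M$, coordinates $t_P$, and a basis of $E$. We say that $W$ has \emph{slope} $\sigma$ if, for some integer $m\ge1$:
\begin{enumerate}
\item[(a)] a change of basis multiplies $W$ by the $m$th power of its determinant;
\item[(b)] the norm $|W|$ is independent of the choice of the $t_P$ and of any labelling of the zeros;
\item[(c)] replacing $\omega$ by $\lambda\omega$ multiplies $|W|$ by $|\lambda|^{-m\sigma}$;
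\item[(d)] for unit area surfaces and orthonormal bases, $|W|\le C\ell^{-C}$ for some constant $C$.
\end{enumerate}
The flat disc of radius $\ell/2$ about $P$ is embedded. So any given Taylor coefficient of $y_\beta$ in $t_P$ is at most $C\ell^{-C}\|\beta\|$. This will give (d) in our applications.

\begin{proposition}\label{prop:slope}
Suppose $W$ has slope $\sigma$ and does not vanish identically on the orbit closure $\N\subset\M$. Then $\Lambda_\N(V)\le\sigma$. If equality holds, the line spanned by $W$ is constant along almost every Teichm\"uller disc in $\N$.
\end{proposition}

\begin{proof}
The function
\[ H=\tfrac1m\log|W|+\sigma\log\|\omega\|-\log\|\beta_1\wedge\dots\wedge\beta_r\| \]
is well defined on $\N$, invariant under scaling, and finite almost everywhere. By (d) its positive part is integrable. Along almost every disc, (\ref{eq:KF}) gives
\[ \Delta H=2(\Phi-\sigma)+\tfrac1m\Delta\log|W|, \]
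and the last term is a non-negative measure.

Let $\mathsf A$ be the operator of averaging over the circle of radius one in the disc. It preserves integrals over $\N$. By Green's formula, $u=\mathsf AH-H$ is the integral of $\Delta H$ against a positive radial kernel on the unit ball. In particular $u$ is bounded below. Invariance of the measure gives
\[ \int_\N u=\kappa\big(\Lambda_\N(V)-\sigma\big)+R, \]
where $\kappa>0$ and $R\ge0$ is the contribution of $\Delta\log|W|$.

The truncation $H_T=\max(H,-T)$ is integrable, so $\int(\mathsf AH_T-H_T)=0$. The integrand is at least $u$ where $H\ge-T$, and is non-negative elsewhere. Letting $T\to\infty$, we obtain $\int u\le0$. Hence $\Lambda_\N(V)\le\sigma$.

If equality holds then $R=0$, so $\log|W|$ is harmonic on almost every disc. Its Laplacian dominates the pullback of the Fubini--Study form, so the line spanned by $W$ is constant there.
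\end{proof}

\begin{proposition}\label{prop:theta}
We have $\Lambda(\M)\le\Theta$. If equality holds, each $A_d$ is locally constant on $\M^\circ$, as a subspace of $\prod_P\C[t_P^{-1}]$.
\end{proposition}

\begin{proof}
Let $J$ range over the sets of $r$ pairs $(P,j)$ such that the ratios $j/n_P$ are the generic weights of $E$, with multiplicity. Let $W_J$ be the determinant formed from the coefficients of $t_P^j$ in $y_{\beta_1},\dots,y_{\beta_r}$. Replacing $\omega$ by $\lambda\omega$ multiplies $t_P$ by $\lambda^{1/n_P}$, so $W=(W_J)$ has slope $\Theta$.

On $\M^\circ$, choose a basis adapted to the filtration $F_d$. The determinants are then block triangular. Up to nonzero constants, they are the products of Pl\"ucker coordinates of the spaces $A_d$. So $W\ne0$ there, and its line determines every $A_d$. Proposition \ref{prop:slope} gives the inequality.

In the case of equality, the finite set of lines obtained from all labellings and all choices of the $t_P$ is constant along almost every orbit. By ergodicity it is constant almost everywhere. By continuity the line of $W$ is locally constant on $\M^\circ$.
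\end{proof}

Propositions \ref{prop:clifford} and \ref{prop:theta} prove the inequality in Theorem \ref{thm:main}.

\section{The case of equality}\label{sec:eq}

In this section and the next, $r\ge2$. We pass to the quotient described in Section \ref{sec:back} and shrink $\M^\circ$, so that all its surfaces are minimal. Both sections use the following criterion.

\begin{lemma}\label{lem:cyclic}
Suppose that, for a dense set of $(X,\omega)$ in an open subset of $\M^\circ$, there is a nonconstant function $x\in E/\omega$ with
\[ d\log(\omega/dx)\in\C(x)\,dx. \]
Then, after discarding a nowhere dense set of these surfaces, $x$ has degree two.
\end{lemma}

\begin{proof}
The conjugates of $\omega/dx$ over $\C(x)$ are constant multiples of one another. So $\C(x,\omega/dx)$ is a cyclic extension of $\C(x)$, of some degree $n$. The corresponding curve carries the independent holomorphic forms $\omega$ and $x\omega$, and so equals $X$ by minimality. A generator $T$ of the deck group satisfies $T^*\omega=\zeta\omega$, where $\zeta$ has order $n>1$.

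Locally only finitely many mapping classes $T$ and roots of unity $\zeta$ occur. If a pair occurs on a set which is dense in some open set, then the corresponding classes $\omega$ span $V$. Thus $T^*=\zeta$ on $V$. Since $V$ is defined over $\R$, we get $\zeta=-1$ and $n=2$.
\end{proof}

Now assume that $\Lambda(\M)=(r+1)/2$. Equality then holds in both Propositions \ref{prop:clifford} and \ref{prop:theta}.

\paragraph{Deformations which fix the curve.}

\begin{lemma}\label{lem:fixed}
Let $\alpha$ be a local section of $F_\delta$, and let $(X_s,\omega_s)$ be an integral curve of $[\alpha]$. Then $X_s$ is a fixed curve $X$, and $\partial_s\omega_s=\alpha$ as forms on $X$.
\end{lemma}

\begin{proof}
Every $\beta\in E$ has degree at most $1-\delta$, so $y_\alpha\beta/\omega$ is regular. By (\ref{eq:var}), $L_D\beta$ is holomorphic. Hence $E$ is parallel along the path. For a flat section $\beta$ of $E$, the form $L_D\beta$ is holomorphic and exact, so it vanishes.

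It follows that $D$ annihilates the ratios $\beta/\beta'$ of flat sections, and commutes with the derivation $h\mapsto dh/\beta'$. These ratios and their iterated derivatives generate the function field of a curve to which all of $E$ descends. By minimality that curve is $X_0$.

Finitely many of these functions therefore map $X_0$ birationally onto a curve. They are constant along the flow of $D$, so they map every nearby $X_s$ onto the same curve. The resulting maps $X_s\to X_0$ are isomorphisms, because the two curves have the same genus $g\ge2$. They trivialize the family, and $D=\partial_s$ in this trivialization.
\end{proof}

\paragraph{The Gauss map.}
Let $G:X\to\Gamma\subset\PP(E^*)$ be the map onto its image defined by the linear system $E$.

\begin{lemma}\label{lem:block}
There is a nonzero $a\in A_\delta$, with support $S$, such that $A_{1-\delta}|_S$ is one-dimensional.
\end{lemma}

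\begin{proof}
Suppose first that $\delta<1/2$. Take $a$ and $S'$ as in Proposition \ref{prop:clifford}. Then $A_\delta A_\delta\subset A_{2\delta}|_{S'}=aA_\delta$. So $A_\delta/a$ is a unital subalgebra of $\C^{S'}$, and consists of the functions constant on the blocks of a partition. Let $S$ be a block and replace $a$ by its restriction to $S$. Part (2) of that proposition gives the result.

Now let $\delta=1/2$, so that $F_\delta=E$. By Lemma \ref{lem:fixed}, the generic fibre of the map from $\M$ to the moduli space of curves is open in $E$. We may therefore assume that $\omega$ is a general member of $E$ on a fixed curve $X$.

At a base point of $E$, every $\beta/\omega$ is regular. The other zeros of $\omega$ are simple, and form the preimage of a general hyperplane section of $\Gamma$. At such a zero define $e_P\in E^*$ by $e_P(\beta)=(\beta/dt_P)(P)$. It spans the line $G(P)$. The space $A_{1/2}$ is the image of $E$ under the functionals $e_P$. If $r=2$ there is nothing to prove, so let $r\ge3$.

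Since $A_{1/2}$ is locally constant, any relation $\sum_P\mu_Pe_P=0$ persists, with the same coefficients, under analytic continuation of $\omega$ in $E$. Fix a point $p$ of the hyperplane section. Monodromy is transitive on the section. So we can continue until the hyperplane is close to a general tangent hyperplane, with $p$ one of the two points $p,p'$ near the tangency.

Let $s$ be a parameter transverse to the tangent hyperplanes. At a zero $P$ over $p$ or $p'$, the derivative of $\omega$ has order $s^{1/2}$. Hence $e_P$ is $s^{-1/4}$ times a holomorphic function of $s^{1/2}$. Going twice around $s=0$ changes the signs of these $e_P$ and fixes the others. Therefore the terms over $p$ and $p'$ sum to zero. As $p$ and $p'$ are distinct lines in $E^*$, the terms over $p$ sum to zero.

Thus every relation splits along the fibres of $G$. So $A_{1/2}$ is a direct sum of lines supported on distinct fibres, and we take $a$ in one of them.
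\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a$ and $S$ from Lemma \ref{lem:block}. Since $A_\delta$ is locally constant, there is a local section $\alpha$ of $F_\delta$ with leading term $a$. Follow an integral curve $(X,\omega_s)$ of $[\alpha]$, and put
\[ x=\alpha/\omega_s=\partial_s\omega_s/\omega_s . \]
The poles of $x$ are simple, and for generic $s$ they are exactly the zeros of $\omega_s$ which move with $s$. In particular the points of $S$ move, and have $n_P=1/\delta=k$.

No other zero moves. Indeed, a moving zero $Q\notin S$ would have $1/n_Q<\delta$. For generic $s$ it would not be a base point of $E$. Some form in $E$ would then have degree at least $1-1/n_Q>1-\delta$, which is impossible.

\emph{The function $x$ generates $\C(\Gamma)$.} For $P\in S$, the part of $\beta/\omega$ of degree $1-\delta$ at $P$ is given by the value $(\beta/dt_P)(P)$. By Lemma \ref{lem:block} these functionals are proportional. So for generic $s$ the set $S$ lies in one fibre of $G$, over a moving point of $\Gamma$. Every point of that fibre is a moving zero of $\omega_s$, so $S$ is the whole fibre. Thus $x$, which is a rational function on $\Gamma$, has a single simple pole there.

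\emph{The curve $X$ is hyperelliptic.} Let $P_s,Q_s\in S$, and let $\phi$ be the local isomorphism of $X$ over $\Gamma$ taking $P_s$ to $Q_s$. There is a holomorphic function $\rho$ with $\phi^*\beta=\rho\beta$ for all $\beta\in E$. Taking $\beta=\omega_s$ shows that $t_Q\circ\phi=\rho(P_s)^{1/k}t_P+\cdots$. Hence
\[ \frac{(\beta/dt_Q)(Q_s)}{(\beta/dt_P)(P_s)}=\rho(P_s)^{1-1/k}. \]
The left side is independent of $s$, because $A_{1-\delta}$ is locally constant. So $\rho$ is constant.

For each generic $s$, the branches of $\omega_s/dx$ over $\Gamma$ therefore differ by constant factors. This means that $d\log(\omega_s/dx)\in\C(x)\,dx$. By Lemma \ref{lem:cyclic}, we may assume that $x$ has degree two. Then $X$ has a hyperelliptic involution $\iota$, and $S=\{P,\iota P\}$.

\emph{The rank is full.} Fix $\beta\in E$ on the fixed curve $X$. By (\ref{eq:filip}), its relative class lies in $T\M$ for every $s$. Differentiating in $s$ gives a vector $c\in T\M$ with $c_Q=\beta(\partial_sQ_s)$. It is supported on $S$, and $c_{\iota P}=-c_P\ne0$ for generic $s$.

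Let $\gamma\in V^\perp$ be holomorphic. The form $x\gamma$ is anti-invariant under $\iota$, so (\ref{eq:res}) gives
\[ 0=\langle\nabla_c\alpha,\gamma\rangle=-2c_P\Res_P x\gamma . \]
Thus $\gamma$ vanishes at the moving point $P_s$, and so $\gamma=0$. Hence $V=H^1(X)$, and $\M$ is a hyperelliptic locus by \cite{MW}.

Finally, by \cite[Corollary 1]{EKZ}, the hyperelliptic locus of a genus zero stratum $\mathcal Q(d_1,d_2,\dots)$ has
\[ \Lambda=\frac14\sum_{d_j\text{ odd}}\frac1{d_j+2}. \]
There are $2r+2$ odd orders $d_j$. So $\Lambda=(r+1)/2$ exactly when all of them equal $-1$. This proves both directions.
\end{proof}

\section{Forms vanishing to high order}\label{sec:weight}

We now prove Theorem \ref{thm:weight}, in which $\theta=1-\delta$. Let $0\ne a\in A_\delta$. By Proposition \ref{prop:mult}, the space $A$ contains every positive power of $a$ of degree less than $1$. Since $\dim A=r-1$, we get $r\delta\ge1$. This is the first assertion.

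Assume now that $r\ge7$ and $(r-1)\delta<1$. Then $a,\dots,a^{r-1}$ is a basis of $A$, and $E_j=F_{j\delta}$ has dimension $j+1$ for $j<r$. Choose a nonconstant $x\in E_1/\omega$.

\begin{lemma}\label{lem:poly}
For $k\le3$, the space $E_k/\omega$ consists of the polynomials in $x$ of degree at most $k$.
\end{lemma}

\begin{proof}
Let $Y_j=\{y_\beta:\beta\in E_j\}$, and let $I_j\subset\mathcal O$ be the ideal it generates. If $\beta$ is a section of $E_j$ over $\M^\circ$, then $\partial y_\beta\in I_j$. So (\ref{eq:var}) and the proof of Proposition \ref{prop:mult} give
\begin{equation}\label{eq:YI}
Y_i\cdot(E_j/\omega)\subset Y_{i+j}+I_j\qquad(i+j<r).
\end{equation}
Taking $j=1$ shows that $xI_i\subset I_{i+1}$. By induction, $x^jY_k\subset Y_{k+j}+I_j$ for $1\le j\le k$.

A general element $y\in Y_k$ generates $I_k$. Let $h$ lie in the span of $x,\dots,x^k$ and $E_k/\omega$. Since $2k<r$, we have $yh\in Y_{2k}+I_k$. The polar part of $h$ is determined by $yh$ modulo $I_k$, and
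\[ \dim\,(Y_{2k}+I_k)/I_k\le\dim Y_{2k}/Y_k=k. \]
The polar parts of $x,\dots,x^k$ are independent, so they span the polar parts of all such $h$. Thus every element of $E_k/\omega$ is a polynomial of degree at most $k$. The two spaces have the same dimension, so they are equal.
\end{proof}

\paragraph{A Lie algebra of deformations.}
Let $U$ be a small open set in the space of triples $(X,\omega,x)$, where $x$ ranges over the nonconstant elements of $E_1/\omega$. Consider the vector fields $D$ on the universal curve over $U$ which are holomorphic away from the poles of $x$, project to vector fields on $U$, and satisfy
\[ Dx=v(x),\qquad L_D\omega=p(x)\,\omega. \]
Here $v$ and $p$ are polynomials whose coefficients are holomorphic functions on $U$. These fields form a Lie algebra. We say that $D$ has \emph{order} $n$ if $v$ has degree exactly $n$ at every point of $U$.

Every order occurs. Affine changes of $x$ give orders $0$ and $1$. For $i=1,2$, let $D_i$ be the lift of $[x^i\omega]$ from Lemma \ref{lem:var}. It is holomorphic at any zero of $\omega$ where $x$ is finite, since $y_{x^i\omega}=O(z)$ there. With $\eta=L_{D_i}(x\omega)\in E_{i+1}$, we have
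\[ D_ix=\eta/\omega-x^{i+1}. \]
By Lemma \ref{lem:poly} and (\ref{eq:lead}), this is a polynomial of degree $i+1$ with leading coefficient $-\delta/(1-i\delta)$. So $D_1$ and $D_2$ have orders $2$ and $3$. If $D$ has order $n\ge3$, then $[D_1,D]$ has order $n+1$, because differentiating coefficients contributes only terms of degree at most $n$.

\begin{proof}[Proof of Theorem \ref{thm:weight}]
Fix a point of $U$. Since $U$ is finite-dimensional, some nontrivial constant linear combination of fields of distinct orders projects to zero at that point. On the fibre it equals $v(x)\,\partial/\partial x$ with $v\ne0$. Writing $\omega=f\,dx$, we obtain $(vf)'=pf$. So $d\log(\omega/dx)\in\C(x)\,dx$. By Lemma \ref{lem:cyclic}, the generic $X$ is hyperelliptic and $x$ is its hyperelliptic map.

Let $b_1,\dots,b_m$ be the finite critical values of $x$. A field $D$ as above moves $b_j$ with velocity $v(b_j)$. Since all orders occur, the map $(b_1,\dots,b_m):U\to\C^m$ is a submersion. Thus $\M$ dominates the moduli space of hyperelliptic curves. The monodromy of that space is Zariski dense in the symplectic group \cite{AC}, so $V=H^1(X)$. By \cite{MW}, $\M$ is a hyperelliptic locus.
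\end{proof}

\section{Rank two and Teichm\"uller curves}\label{sec:third}

Let $\M$ have rank two and dimension four, and be defined over $\Q$. Then $T\M\cong V$. The Hodge structure on $V$ defines an algebraic map $\varphi$ from $\M$ to a Siegel modular threefold, which we take with level structure. Its derivative sends $\xi$ to the symmetric form
\[ Q_\xi(\beta,\gamma)=\langle\nabla_\xi\beta,\gamma\rangle \]
on $E$. Note that $Q_\xi(\omega,\gamma)=\langle\xi,\gamma\rangle$ and $Q_{[\omega]}=0$. So the trilinear form $Q_{[\alpha]}(\beta,\gamma)$ on $E$ vanishes whenever one of its arguments is $\omega$.

Given a basis $\beta_1,\beta_2$ of $E$, choose $\alpha$ with $\omega\wedge\alpha=\beta_1\wedge\beta_2$, and set
\[ W=Q_{[\alpha]}(\alpha,\alpha)=\sum_P\Res_P\,y_\alpha\frac{\alpha^2}{\omega}. \]
This does not depend on the choice of $\alpha$. A change of basis multiplies it by the cube of the determinant, and replacing $\omega$ by $\lambda\omega$ multiplies it by $\lambda^{-4}$. It is a polynomial in finitely many Taylor coefficients of $y_\alpha$. So $W$ has slope $4/3$.

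\begin{proposition}\label{prop:nonzero}
The function $W$ does not vanish identically on $\M$.
\end{proposition}

\begin{proof}
Suppose that it does. Then $\ker d\varphi=E$ everywhere. Along a connected component of a fibre of $\varphi$, both the Hermitian space $E$ and the two-dimensional space $\Pi=\operatorname{im}d\varphi$ of quadratic forms on it are constant. The map from this component to $E$ given by $\omega$ is algebraic and \'etale, so its image is dense.

For $\omega$ in this image, the Ahlfors--Rauch formula for the Teichm\"uller direction shows that $\Pi$ contains the form
\[ B_\omega(\beta,\gamma)=\int_X\frac\beta\omega\,\frac\gamma\omega\,|\omega|^2. \]
Here $B_\omega(\omega,\gamma)$ is the Hermitian product $(\gamma,\omega)$. Also $|B_\omega(\beta,\beta)|\le\|\beta\|^2$, with equality only for $\beta\in\C\omega$. By compactness, for \emph{every} nonzero $e\in E$ there is a form $B\in\Pi$ with $B(e,\gamma)=(\gamma,e)$ for all $\gamma$.

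The pencil $\Pi$ contains a form of rank one. Choose orthonormal coordinates $s_1,s_2$ on $E$ so that $s_2^2\in\Pi$. Taking $e=(1,0)$ gives a form $s_1^2+\kappa s_2^2$ in $\Pi$. So $\Pi$ is spanned by $s_1^2$ and $s_2^2$. For a generic $\omega=(a,b)$ this forces
\[ B_\omega=(\bar a/a)\,s_1^2+(\bar b/b)\,s_2^2. \]
Then $\beta=(a,-b)$ satisfies $|B_\omega(\beta,\beta)|=\|\beta\|^2$ and is not a multiple of $\omega$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:third}]
Propositions \ref{prop:slope} and \ref{prop:nonzero} give $1+\lambda_2\le4/3$, which is the first assertion.

By \cite{EFW}, in each genus all but finitely many non-arithmetic closed orbits have quadratic trace field and lie in one of finitely many four-dimensional orbit closures of rank two defined over $\Q$. Let $\M$ be one of these, and let $\N\subset\M$ be such a closed orbit. Since $V$ is rational, its restriction to $\N$ is the sum of $T\N$ and its Galois conjugate. If $W$ does not vanish identically on $\N$, Proposition \ref{prop:slope} shows that the conjugate exponent is at most $1/3$.

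It remains to consider the closed orbits on which $W$ vanishes. The closure of their union is a proper closed invariant subset of $\M$, and hence a finite union of smaller orbit closures. The tangent space of each of these is a proper symplectic subspace of $V$, so each is itself a closed orbit. There are therefore only finitely many exceptions.
\end{proof}

\end{document}
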